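# The Néron–Ogg–Shafarevich criterion for K3 surfaces in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a K3 surface over a Henselian discretely valued field has potentially good reduction if and only if inertia acts on its second ℓ-adic cohomology through a finite group. There is no restriction on the residue characteristic or on the degree, and semistable reduction is not assumed.

## 1. Introduction

Let $K$ be a Henselian discretely valued field of residue characteristic $p>0$. A *smooth model* of a K3 surface $X/K$ is a smooth proper algebraic space over $\mathcal O_K$ with generic fibre $X$. Its special fibre is again a K3 surface. We say that $X$ has *potentially good reduction* if it has a smooth model after a finite extension of $K$.

**Theorem 1.1.** *Let $X$ be a K3 surface over $K$, and let $\ell\ne p$ be a prime. Then $X$ has potentially good reduction if and only if inertia acts on $H^2(X_{\overline K},\mathbb Q_\ell)$ through a finite group.*

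Here $p$ is any prime, and $K$ has characteristic $0$ or $p$. The theorem proves the good reduction conjecture stated in [BY, §1.1]. The question also appears in the introduction of [MP1].

### Previous results

The analogue in residue characteristic $0$ follows from the theorems of Kulikov and Persson–Pinkham. For $p>0$ the following was known.

- Matsumoto [Mat1], building on [Mau, §4], proved the criterion when $X$ has a polarization of degree less than $p-4$.
- Liedtke–Matsumoto [LM] and Chiarellotto–Lazda–Liedtke [CLL] proved finer criteria, assuming that $X$ has a Kulikov model after a finite extension.
- Bragg and Yang [BY] treated $p$-adic fields with $p>2$, for surfaces carrying a line bundle of degree prime to $p$. Their result was conditional on a Hecke orbit conjecture, which D'Addezio and van Hoften [DvH] then proved. To my knowledge this was the best general result.
- For $p=2$, special families had been treated, notably Kummer surfaces [LS, Mat2].

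Theorem 1.1 removes both remaining restrictions. It covers $p=2$, and it covers surfaces on which every line bundle has degree divisible by $p$. Its proof does not use the Hecke orbit conjecture. We make no claim about Kulikov models when the monodromy is infinite.

**Corollary 1.2.**

1. *Suppose $\mathcal O_K$ is excellent with perfect residue field. Then $H^2(X_{\overline K},\mathbb Q_\ell)$ is unramified if and only if $X$ has a smooth model over a finite unramified extension of $K$.*
2. *A K3 surface with complex multiplication over a number field has potentially good reduction at every finite place.*
3. *If $p$ is odd and $p^2\nmid d$, the integral period map of [MP1] for quasi-polarized K3 surfaces of degree $2d$ is surjective in characteristic $p$.*

### Method

We use the idea behind Maulik's proof of Artin's conjecture [Mau]. One first finds complete curves in the locus under study. An automorphic form is a section of a power of the ample Hodge bundle, so it must vanish somewhere on each such curve. This forces the locus to meet a special locus on which the answer is known. Maulik's forms are Borcherds products, and his special locus consists of elliptic K3 surfaces.

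We apply this idea to the locus $Z$ of *counterexamples* to Theorem 1.1, inside the special fibre of a Shimura variety. Our forms are the higher Hasse invariants of [GK, O2], and our special locus is the supersingular locus. There are three steps.

1. The set $Z$ is closed and Hecke-stable. The use of twisted sheaves for this is due to Bragg and Yang. We obtain closedness by flattening, so no integral period map is needed.
2. A Hecke-stable closed set of positive dimension contains a complete curve. The Hasse invariants then force $Z$, if nonempty, to contain a supersingular point. The strategy of driving Hecke orbits to supersingular points goes back to Chai [Ch].
3. The set $Z$ has no supersingular point. Here ampleness shows that the supersingular locus is connected and, as in [Mau], we use that supersingular K3 surfaces do not degenerate.

**Notation.** Put $k=\overline{\mathbb F}_p$ and $W=W(k)$. Let $\Omega$ be an algebraic closure of $W[1/p]$, with valuation ring $\mathcal O$. Fix an isomorphism $\Omega\cong\mathbb C$. A K3 surface over $\Omega$ is *good* if it has a smooth model over the integers of a finite extension of $W[1/p]$.

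## 2. Smooth models

We use two standard facts. First, two smooth models of a K3 surface over a discrete valuation ring have isomorphic geometric special fibres. Indeed, the special fibres are birational by the theorem of Matsusaka–Mumford [MM]; see also [LM, §4]. The second fact is the following; see [LM, §4] and [O1, §2].

**Lemma 2.1.** *Let $R$ be a complete discrete valuation ring with residue field $k$. Let $X$ be a K3 surface with a smooth model over $R$, and let $\xi$ be a nef line bundle on $X$ with $\xi^2>0$. Then $X$ has a smooth model on which the specialization $\xi_0$ of $\xi$ is nef.*

*Proof.* We recall the argument, which works in every characteristic. The class $\xi_0$ is effective. If it is not nef, then $\xi_0\cdot C<0$ for some $(-2)$-curve $C$.

By [A2], the formal neighbourhood of $C$ in the model is a simultaneous resolution of a deformation $xy=(z-a)(z-b)$ of a node, with $a,b\in R$. We have $a\neq b$, since $C$ cannot lift to $X$. Replace the blowup of $(x,z-a)$ by the blowup of $(x,z-b)$. By [A1, Theorems 3.1 and 3.2] this gives another smooth model.

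The special fibre is unchanged, and $\xi_0$ is replaced by $\xi_0+(\xi_0\cdot C)C$. The degree of $\xi_0$ against a fixed ample class is a positive integer and has decreased. So the process terminates. ∎

Two lattices in a quadratic space are *$\ell$-neighbours* if both are self-dual at $\ell$ and their intersection has index $\ell$ in each.

**Proposition 2.2.** *Let $\ell\ne p$ be an odd prime, and let $X,X'$ be K3 surfaces over $\Omega$. Suppose there is a Hodge isometry $H^2(X,\mathbb Q)\cong H^2(X',\mathbb Q)$ under which the integral lattices are $\ell$-neighbours. If $X$ is good, so is $X'$.*

*Proof.* Choose $b/\ell\in H^2(X',\mathbb Z)\setminus H^2(X,\mathbb Z)$. Then $b\in H^2(X,\mathbb Z)$ is not divisible by $\ell$, we have $b^2\in2\ell^2\mathbb Z$, and
$$H^2(X',\mathbb Z)=\{c\in H^2(X,\mathbb Z): c\cdot b\in\ell\mathbb Z\}+\mathbb Z\,b/\ell. \tag{1}$$

**Step 1: twisted sheaves over a field.** Let $Y$ be a K3 surface over an algebraically closed field of characteristic different from $\ell$, and let $0\ne\beta\in H^2(Y,\mu_\ell)$. A twisted sheaf $F$ on the associated $\mu_\ell$-gerbe has a rational Mukai vector
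$$v(F)=\operatorname{ch}(F)\sqrt{\operatorname{td}Y}=(r,c,s),\qquad \ell c\in\operatorname{Pic}Y.$$
If $0<r<\ell$, then $c\neq0$. Otherwise $(\det F)^{\otimes\ell}$ would be trivial, which forces $r\beta=0$.

For an ample class $H$, let $N(Y,\beta,H)$ be the moduli space of slope-stable twisted sheaves with $v=(\ell,0,0)$. Call $H$ *general* if it is orthogonal to no $c\in\operatorname{Pic}Y$ with $-2\ell^4\le c^2<0$. General classes exist, since these walls are locally finite.

For general $H$, every slope-semistable sheaf with $v=(\ell,0,0)$ is slope-stable. Suppose not, and let $(r_i,c_i,s_i)$ be the vectors of its stable factors $F_i$. Then $c_i\ne0$ and $c_i\cdot H=0$, so $c_i^2<0$. Stability and Serre duality give
$$2r_is_i-c_i^2=\chi(F_i,F_i)\le2.$$
Since $\sum s_i=0$, we get $\sum(-c_i^2)/r_i\le2\ell$. Hence $-(\ell c_i)^2\le2\ell^4$, contradicting generality.

We use two known results.

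- **(T1)** [Li]. Slope stability of twisted sheaves on projective surfaces is open, and stable sheaves with fixed invariants are bounded. In a projective family over a discrete valuation ring, a slope-semistable twisted sheaf has a slope-semistable specialization (Langton's theorem). In particular $N(Y,\beta,H)$ is proper for general $H$.
- **(T2)** [Y, Theorems 3.16 and 3.19]. Suppose the field is $\mathbb C$, the class $H$ is general, and $\beta=b\bmod\ell$ with $b^2\in2\ell^2\mathbb Z$. Then $N(Y,\beta,H)$ is a K3 surface. Its Hodge lattice is $v_b^\perp/\mathbb Zv_b$, where $v_b=e^{b/\ell}(\ell,0,0)=(\ell,b,b^2/2\ell)$ lies in the Mukai lattice twisted by $b/\ell$.

A vector $(r,c,s)$ is orthogonal to $v_b$ exactly when $s=c\cdot b/\ell-rb^2/2\ell^2$. So the map $(r,c,s)\mapsto c-rb/\ell$ identifies $v_b^\perp/\mathbb Zv_b$ with (1). By the Torelli theorem, $N(X,\beta,H)\cong X'$ for $\beta=b\bmod\ell$ and any general $H$.

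**Step 2: a smooth space with generic fibre $X'$.** Let $\mathcal X/R$ be a smooth model of $X$, with special fibre $X_0$. Enlarge $R$ so that $\operatorname{Pic}X$ is defined over its fraction field. By smooth and proper base change, $\beta$ extends to $\mathcal X$, and its restriction $\beta_0$ to $X_0$ is nonzero.

Choose a general ample class $H_0$ on $X_0$. Let $H$ be its orthogonal projection to $(\operatorname{Pic}X)_{\mathbb Q}\subset(\operatorname{Pic}X_0)_{\mathbb Q}$. Then $H\cdot c=H_0\cdot c$ for all $c\in\operatorname{Pic}X$, and $H^2\ge H_0^2>0$. So $H$ is ample and general, and slopes are preserved by specialization.

Flat families of twisted sheaves on $\mathcal X/R$ with trivialized determinant and $v=(\ell,0,0)$ form an algebraic stack, locally of finite type [Li]. Consider the sheaves that are $H$-stable in characteristic $0$ and $H_0$-stable in characteristic $p$. The complement of this locus is closed in each of the two fibres. It is also stable under specialization, because a destabilizing subsheaf has a flat limit. So the locus is open.

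Removing scalar automorphisms gives an algebraic space $\mathcal N/R$ of finite type. Its geometric generic fibre is $X'$, and its special fibre $\mathcal N_0=N(X_0,\beta_0,H_0)$ is proper.

The space $\mathcal N$ is smooth over $R$. Indeed, the obstruction space $\operatorname{Ext}^2(E,E)_0$ is dual to the space of trace-free endomorphisms of $E$, which is zero. It is also separated. A generic isomorphism between two families over a discrete valuation ring can be scaled to have nonzero reduction, and a nonzero map between stable sheaves with equal Mukai vectors is an isomorphism.

**Step 3: $\mathcal N$ is proper.** We first show that $\mathcal N_0\ne\emptyset$. Lift $(X_0,H_0)$ to a projective family in characteristic $0$ by [De]. The class $H_0$ remains general on the geometric generic fibre. There $\beta_0$ becomes a nonzero class of square zero, so it is the reduction of an integral class with square in $2\ell^2\mathbb Z$. By (T2) the generic fibre carries a stable sheaf with $v=(\ell,0,0)$. By (T1) so does $X_0$.

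Grothendieck's existence theorem with proper supports now gives a closed subspace of $\mathcal N$, proper over $R$, with the same completion along $\mathcal N_0$. This subspace contains an open neighbourhood of $\mathcal N_0$. Since $\mathcal N$ is integral, the subspace is all of $\mathcal N$. Thus $\mathcal N$ is a smooth model of $X'$. ∎

## 3. Supersingular K3 surfaces do not degenerate

A K3 surface in characteristic $p$ has infinite height if and only if its geometric Picard number is $22$ [Mau, Cha, MP1, KM, IIK]. Such surfaces are called supersingular.

**Theorem 3.1.** *A supersingular K3 surface over $k((t))$ has potentially good reduction.*

For $p\ge5$ this is due to Rudakov, Zink and Shafarevich [RZS]. For $p\geq3$ it is [BL, Theorem 5.2.1]. Characteristic $2$ was studied by Rudakov and Shafarevich through quasi-elliptic pencils [RS]. I claim no priority for that case, but give a direct proof of the statement we need. The role of the triple conic is borrowed from Shah [Sha].

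For the rest of this section $p=2$. Let $E$ be an algebraic closure of $k((t))$, with valuation ring $V$ and maximal ideal $\mathfrak m$. A bar denotes reduction modulo $\mathfrak m$.

### 3.1. Double points

In an equation $w^2=g$ we may change $g$ by a square, so we discard square monomials. We use the classification of rational double points (RDPs) [Lip, §24].

A singular point $w^2=g(x,y)$ at the origin is a node if $xy$ occurs in $g$. Otherwise $g$ has order at least $3$. The point is then an RDP if it is isolated and the cubic part of $g$ has at least two distinct factors. (With three distinct factors it is automatically isolated.) It is also an RDP if the cubic part is $y^3$ and one of $x^3y$, $x^5$ occurs.

So, after a linear change of coordinates, a singular point that is not an RDP has one of the following types.

- **(a)** The cubic part is $xy^2$, and the singularity is not isolated.
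- **(b)** The cubic part is $y^3$. For the weights $\operatorname{wt}x=1$, $\operatorname{wt}y=2$, we have $g=y^3+\beta x^4y+(\text{terms of weight}>6)$.
- **(c)** The cubic part is zero.

**Lemma 3.2.** *Let $G$ be a ternary sextic over $k$ that is not a square. If $w^2=G$ has a singular point that is not an RDP, then it has one of type (b) or (c).*

*Proof.* Suppose not. Then there is an irreducible plane curve $C=\{f=0\}$, of degree $c$, all of whose points are singular of type (a).

A local equation $g$ has zero differential in $k(C)$, so it is a square there. Thus $g=a^2+fb$ at the generic point of $C$. Since $dg$ vanishes along $C$, we get $f\mid b$. Hence $f^2$ divides both partial derivatives of $g$. At a point of type (a), $g_x$ has order $2$. So $C$ is smooth.

It follows that $G|_C$ is the square of a section of $\mathcal O_C(3)$, and this section lifts to a cubic form. By the same differentiation, $G=f^2B$ modulo squares. Since $G$ is not a square, $c\in\{1,2\}$.

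The differential $d(B|_C)$ is a section of $\Omega^1_C(6-2c)$. This bundle has degree $c(3-c)=2$, so the section has a zero. At such a point the cubic part of $g$ is a multiple of a cube, which contradicts type (a). ∎

### 3.2. An optimal equation

Modulo squares, a sextic is uniquely of the form $G=yzA_1+zxA_2+xyA_3$, where the $A_i$ are quadratic forms in $x^2,y^2,z^2$. Let $\operatorname{Res}(G)$ be the resultant of these three quadratic forms. It has degree $4$ in each $A_i$.

The $A_i$ are the mixed second derivatives of $G$. Expanding at $(0:0:1)$ shows that their common zeros are exactly the singular points of $w^2=G$ that are not nodes. So the irreducible polynomial $\operatorname{Res}$ is $\mathrm{GL}_3$-invariant up to a power of the determinant.

If $\operatorname{Res}(G)\ne0$, then $w^2=G$ is a nodal K3 surface. Its polarized automorphism group is finite, so $G$ has finite stabilizer. Hence all $\mathrm{GL}_3$-orbits in $\{\operatorname{Res}\ne0\}$ have the same dimension and are closed in that open set.

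By Shimada [Shi], every supersingular K3 surface over $E$ is the minimal resolution of a surface $w^2=G_*$ with $21$ nodes. Fix such a $G_*$ for our surface.

Put $q=yz+x^2$. Consider tuples $P=(\epsilon,g_2,g_4,g_6)$, where $\epsilon\in E$ and $g_i$ is a form of degree $i$ in $x,y,z$. Define $Y_P\subset\mathbb P(1,1,1,2,3)$ by
$$q=\epsilon u,\qquad w^2=u^3+g_2u^2+g_4u+g_6.$$
For $\epsilon\ne0$ this is the double plane attached to
$$G_P=q^3+\epsilon g_2q^2+\epsilon^2g_4q+\epsilon^3g_6.$$
Since $q^3=yz\,q^2$ modulo squares, $\epsilon^8$ divides $\operatorname{Res}(G_P)$. Thus $\delta(P)=\operatorname{Res}(G_P)/\epsilon$ is a polynomial that vanishes when $\epsilon=0$.

Let $\Sigma$ be the set of $P$ with $\delta(P)\neq0$ and $G_P\in\mathrm{GL}_3\cdot G_*$ modulo squares. It is Zariski closed in $\{\delta\ne0\}$, and it has integral points with $\epsilon=1$. The integral points of its Zariski closure are the points of an affinoid. By the maximum modulus principle, some integral $P\in\Sigma$ maximizes $|\delta|$. Call such a $P$ *optimal*.

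We note the following:
$$\text{if $P$ is optimal, then }(\bar g_2,\bar g_4,\bar g_6)\ne(0,0,0). \tag{2}$$
Otherwise take $c\in\mathfrak m$ with $|c|$ close to $1$. The tuple $(c\epsilon,g_2/c,g_4/c^2,g_6/c^3)$ is integral, has the same sextic, and has larger $|\delta|$.

We also use a simple *perturbation*. Give $x,y,z$ integer weights with sum zero. Suppose every monomial in the reduction of an integral form has weight at least $0$. Apply the corresponding element of $\mathrm{SL}_3(E)$, with parameter $c\in\mathfrak m$ and $|c|$ close to $1$. The form stays integral, and its reduction is replaced by the part of weight zero.

### 3.3. Proof of Theorem 3.1 for $p=2$

Let $P$ be optimal. The family $Y_P$ is a flat complete intersection in the smooth locus of the weighted projective space. We show that its special fibre has only RDPs. Simultaneous resolution [A2] then gives a smooth model over a finite extension. Suppose, for a contradiction, that the special fibre has a worse singularity.

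**Case 1: $|\epsilon|=1$.** We claim that, using $\mathrm{GL}_3(V)$ and perturbations, we can make $\bar G_P$ equal to $0$ or $q^3$ modulo squares. If $\bar G_P$ is not already a square, place a point of type (b) or (c) at $(0:0:1)$.

In type (c), the quartic part is $xy\,l^2$ with $l$ linear. After a linear change it is a multiple of $xy^3$ modulo squares. For the weights $(3,4,0)$, every monomial of $\bar G_P$ then has weight at least $15$. So every monomial has positive weight for $(2,5,-7)$, and a perturbation makes the reduction zero.

In type (b), perturbing with the weights $(0,1,-1)$ gives $y^3z^3+\beta x^4yz$. If $\beta=0$, a further perturbation gives zero. Otherwise we rescale $x$ to get $\beta=1$, and the form is $q^3$ modulo squares. This proves the claim.

These operations preserve $|\operatorname{Res}|$, and every integral sextic has the form $G_{P'}$ with $P'=(1,0,0,g_6)$. If the reduction is zero, rescaling increases $|\delta|$, contradicting optimality. If the reduction is $q^3$, we contradict (2).

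**Case 2: $|\epsilon|<1$.** At the point $x=y=z=0$, the special fibre is étale locally the cone $q=0$, which is a node. Elsewhere it is the surface
$$w^2=g=u^3+a_2u^2+a_4u+a_6$$
over the conic $C=\{q=0\}$, where $a_i=\bar g_i|_C$. Parametrize $C$ by $(x:y:z)=(s:s^2:1)$. Then $a_i$ is a polynomial in $s$ of degree at most $2i$.

The following integral changes preserve optimality.

1. Apply an element of $\mathrm{SO}(q)(k)$.
2. Replace $w$ by $w+r_1u+r_3$, where $r_i$ is a form of degree $i$.
3. Replace $u$ by $u+r_2$. This changes $q$ to $q+\epsilon r_2$. Restore $q$ by a matrix congruent to $1$ modulo $\mathfrak m$. Such a matrix exists: lift the hyperbolic plane by Hensel's lemma, and take a square root on its orthogonal complement.
4. Replace a multiple of $q$ in some $g_i$ by the same multiple of $\epsilon u$. Then divide by the coefficient of $u^3$, which is congruent to $1$, and rescale $w$.

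We claim that after changes 1–3,
$$\operatorname{ord}_{s=0}a_i>i\qquad(i=2,4,6). \tag{3}$$

Suppose first that the bad singularity is isolated. Since $u^3$ occurs in $g$, it has type (b). Move it to $s=u=0$, and translate $u$ by a multiple of $s$ so that the cubic part is $u^3$. The part of weight $6$ is then $u^3+\beta s^4u$. Translating $u$ by $\sqrt\beta\,s^2$ and removing squares gives (3).

Suppose instead that there is a curve $f=0$ of singular points. As in Lemma 3.2, $f^2$ divides $g_u=u^2+a_4$. So $a_4$ is a square. After translating $u$ we have $a_4=0$, and the curve is $u=0$. Then $da_6=0$, so $a_6$ is a square and can be removed. The section $da_2$ of the degree $2$ bundle $\Omega^1_C(2)$ has a zero, which we move to $s=0$. Removing squares from $a_2$ gives (3).

A monomial $x^ay^bz^c$ of degree $i$ restricts to $s^{\,i+b-c}$. By (3) and change 4, we may assume that every monomial of every $\bar g_i$ has $b>c$. The perturbation with weights $(0,1,-1)$ fixes $q$ and makes all $\bar g_i$ zero. This contradicts (2). ∎

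## 4. The Shimura variety

### 4.1. Known inputs

Fix $d\ge1$. Let $L=U^2\oplus E_8^2\oplus\langle2d\rangle$, of signature $(19,2)$. Up to sign, it is the primitive cohomology lattice of a K3 surface of degree $2d$. Embed $L$ primitively in the even unimodular lattice $\tilde L=U^2\oplus E_8^3$, of rank $28$.

Fix an odd prime $n\ne p$. Let $\tilde{\mathsf K}\subset\operatorname{GSpin}(\tilde L)(\hat{\mathbb Z})$ be the principal congruence subgroup of level $n$, and put $\mathsf K=\tilde{\mathsf K}\cap\operatorname{GSpin}(L)(\mathbb A_f)$. Let $S\to\tilde S$ be the associated finite map of Shimura varieties over $\mathbb Q$. The following facts hold for every $p$.

**(S1)** [Ki, KM; AGHM, §4]. The variety $\tilde S$ has a smooth canonical model $\tilde{\mathcal S}$ over $\mathbb Z_{(p)}$. It is finite over a moduli space of polarized abelian varieties with level $n$ structure. Write $A$ for the resulting Kuga–Satake abelian scheme. Prime-to-$p$ Hecke correspondences extend to finite étale correspondences, and they induce prime-to-$p$ quasi-isogenies of $A$.

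**(S2)** [KM; AGHM, §4; IIK, §4]. The special fibre carries a Hecke-equivariant $F$-crystal $(\mathbf D,\Phi)$ of rank $28$. It has a perfect pairing satisfying $(\Phi x,\Phi y)=p^2\sigma(x,y)$. Its de Rham realization has a Hodge filtration $\lambda\subset\lambda^\perp$, where $\lambda$ is a line bundle. At each geometric point, $\Phi y\in p\mathbf D$ if and only if $y\bmod p$ lies in $\lambda^\perp$. All slopes of $\Phi$ equal $1$ if and only if $A$ is supersingular.

**(S3)** [MP2, Theorem 5.2.11]. The scheme $\tilde{\mathcal S}$ has a projective minimal compactification whose boundary has fibres of dimension at most $1$. A positive power of the Hodge bundle of $A$ extends to an ample bundle on it. That Hodge bundle and $\lambda$ have a common positive power; compare [Mau, §5].

Let $\mathcal S\subset\overline{\mathcal S}$ be the normalizations in $S$ of $\tilde{\mathcal S}$ and of its compactification. They are normal and flat over $\mathbb Z_{(p)}$, of relative dimension $19$. The boundary has fibres of dimension at most $1$. Fix an ample bundle $\omega$ on $\overline{\mathcal S}$ that extends a positive power of $\lambda$. We need no further information about the singularities of $\mathcal S$.

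For $\ell\ne p$, the monodromy of $A$ on $\mathcal S$ factors through $\operatorname{GSpin}(L)(\mathbb Q_\ell)$, by normality. Its action on $L\otimes\mathbb Z_\ell$ defines a local system $\mathbf L_\ell$. The kernel of $\operatorname{GSpin}\to\operatorname{SO}$ consists of scalars. So for a point $s$ over a finite field,
$$A_s\text{ is supersingular}\iff\text{a power of Frobenius acts trivially on }\mathbf L_{\ell,s}. \tag{4}$$

**Lemma 4.1.** *Let $R$ be a discrete valuation ring of residue characteristic $p$, and let $y\in\mathcal S(\operatorname{Frac}R)$. Inertia acts unipotently on $\mathbf L_{\ell,y}$. It acts trivially if and only if $y$ extends to $\mathcal S(R)$.*

*Proof.* Because of the level structure, $A_y$ is semistable [SGA7, IX.4.7]. So inertia acts unipotently on its Tate module. The map $\operatorname{GSpin}\to\operatorname{SO}$ is injective on unipotent elements. Hence inertia is trivial on $\mathbf L_{\ell,y}$ exactly when $A_y$ has good reduction. This is equivalent to the extension of $y$, because $\mathcal S$ is finite over the moduli space of abelian varieties. ∎

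Let $\mathcal S^{ss}\subset\mathcal S_k$ be the locus where $A$ is supersingular. Supersingular abelian varieties have potentially good reduction, so $\mathcal S^{ss}$ is complete by Lemma 4.1.

### 4.2. Hasse invariants

**Lemma 4.2.** *There are reduced closed subschemes*
$$(\mathcal S_k)_{\rm red}=\mathcal S_1\supset\mathcal S_2\supset\dots\supset\mathcal S_{15}=\mathcal S^{ss}$$
*such that $\mathcal S_{h+1}$ is the zero set of a section of a positive power of $\omega$ on $\mathcal S_h$. Whether $s\in\mathcal S_h$ depends only on the $F$-crystal $\mathbf D_s$.*

*Proof.* Put $\Psi_h=p^{1-h}\Phi^h$. Let $\mathcal S_h$ be the set of points at which $\Psi_1,\dots,\Psi_h$ preserve $\mathbf D$. At a point, let $F=\{y\in\mathbf D:\Phi y\in p\mathbf D\}$, so that $\mathbf D/F=\lambda^{-1}$. A point of $\mathcal S_h$ lies in $\mathcal S_{h+1}$ exactly when $\Psi_h\mathbf D\subset F$.

On $\mathcal S_h$ we have $\Psi_hF\subset F$. This is clear for $h=1$. For $h>1$,
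$$\Psi_hF=\Psi_{h-1}(p^{-1}\Phi F)\subset\Psi_{h-1}\mathbf D\subset F.$$

Assume inductively that $\mathcal S_h$ is closed, and evaluate $\mathbf D$ on the Witt vectors of its perfection. Divisibility by powers of $p$ can be checked pointwise there. So $\Psi_h$ induces a $p^h$-linear endomorphism of $\lambda^{-1}$. This is a section of $\lambda^{p^h-1}$ on the perfection, with zero set $\mathcal S_{h+1}$. A power of it descends to a section of a power of $\omega$ on $\mathcal S_h$.

At a point of $\mathcal S_h\setminus\mathcal S_{h+1}$, the operator $\Psi_h$ is integral and is not nilpotent modulo $p$. So $\Phi$ has the slope $1-1/h$, and by duality also the slope $1+1/h$. Each has multiplicity at least $h$, so $h\le14$. Therefore $\mathcal S_{15}=\bigcap_h\mathcal S_h$. On this set all slopes are at least $1$, hence equal to $1$ by duality. Thus $\mathcal S_{15}=\mathcal S^{ss}$. ∎

**Proposition 4.3.** *For every connected component $P$ of $\overline{\mathcal S}_W$, the set $P\cap\mathcal S^{ss}$ is connected.*

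*Proof.* Choose sections $f_1,f_2$ of positive powers of $\omega$ with no common zero on the boundary of $P_k$. Let $Q\subset P_k$ be their common zero set.

Each $Q\cap\mathcal S_h$ is closed in $P$. By Serre vanishing, a power of the section of Lemma 4.2 extends from $Q\cap\mathcal S_h$ to $P$. Hence $Q\cap\mathcal S^{ss}$ is cut out in $P$ by $p$ and $16$ sections of positive powers of $\omega$.

The section ring $\bigoplus_mH^0(P,\omega^m)$ is an excellent normal domain of dimension $21$. So its completion at the graded maximal ideal is a domain. Grothendieck's connectedness theorem [SGA2, XIII.2.1] says that in a complete local domain of dimension $e$, any $r\le e-2$ elements of the maximal ideal cut out a connected subset of the punctured spectrum. Since $17\le19$, the set $Q\cap\mathcal S^{ss}$ is connected.

By Lemma 4.2, every irreducible component of $P\cap\mathcal S^{ss}$ has dimension at least $19-14=5$. Each is complete, so it meets $Q$. The proposition follows. ∎

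## 5. Hecke-stable closed sets

Fix a prime $\ell\ge5$ that does not divide $2dnp$. A self-dual $\mathbb Z_\ell$-lattice $\Lambda$ of rank $21$ has
$$\nu=(\ell^{20}-1)/(\ell-1)$$
neighbours, one for each isotropic line in $\Lambda/\ell\Lambda$. If $e,f$ is a hyperbolic pair and $\Lambda=\mathbb Z_\ell e\oplus\Lambda_0\oplus\mathbb Z_\ell f$, the neighbour attached to the line of $e$ is
$$\Lambda'=\mathbb Z_\ell\,\ell^{-1}e\oplus\Lambda_0\oplus\mathbb Z_\ell\,\ell f. \tag{5}$$

By (S1) and normalization, the corresponding Hecke correspondence extends to finite étale maps $p_1,p_2:\mathcal T\to\mathcal S$ of degree $\nu$. There is an isometry $p_1^*\mathbf L_\ell[1/\ell]\cong p_2^*\mathbf L_\ell[1/\ell]$. It identifies the fibre of $p_1$ over $s$ with the set of neighbours of $\mathbf L_{\ell,s}$. We also have $p_1^*\omega\cong p_2^*\omega$.

Normalize $\overline{\mathcal S}$ in $\mathcal T$ along $p_i$. The boundary has codimension at least $2$, so the result is $\operatorname{Proj}\bigoplus_mH^0(\mathcal T,p_i^*\omega^m)$. This scheme $\overline{\mathcal T}$ is independent of $i$. So both maps extend to finite maps $\overline{\mathcal T}\to\overline{\mathcal S}$, with $p_i^{-1}(\mathcal S)=\mathcal T$ and $p_1^*\omega\cong p_2^*\omega$.

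Call a closed set $Y\subset\mathcal S_k$ *Hecke-stable* if $p_1^{-1}Y=p_2^{-1}Y$.

For a nonzero endomorphism $N$ of $\Lambda[1/\ell]$, put $w(N,\Lambda)=\ell^a$, where $a$ is the largest integer with $N\Lambda\subset\ell^a\Lambda$. The next lemma is analogous to the contraction inequalities for Margulis functions in homogeneous dynamics.

**Lemma 5.1.** *If $N\ne0$ is nilpotent and skew-adjoint, then*
$$\sum_{\Lambda'}w(N,\Lambda')\le\tfrac7{10}\,\nu\,w(N,\Lambda),$$
*where $\Lambda'$ runs over the neighbours of $\Lambda$.*

*Proof.* Scale $N$ so that $w(N,\Lambda)=1$. The skew-adjoint endomorphisms of a self-dual lattice form its second exterior power. By (5), $\ell\wedge^2\Lambda'\subset\wedge^2\Lambda$. Hence $w(N,\Lambda')\le\ell$ for every $\Lambda'$.

Suppose $w(N,\Lambda')\ge1$. Then $Ne\in\ell\Lambda'\subset\mathbb Z_\ell e+\ell\Lambda$. Since $N$ is nilpotent, $e$ lies in the kernel of $N\bmod\ell$.

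The map $N\bmod\ell$ is nonzero and alternating, so its kernel lies in a subspace of dimension $19$. The quadratic form is not identically zero on that subspace, so it has at most $2\ell^{18}$ zeros there. Thus at most $2\ell^{18}/(\ell-1)$ neighbours have $w\ge1$. All the others have $w\le1/\ell$. Since $\nu>\ell^{19}$, the sum is at most
$$\frac\nu\ell+\frac{2\ell^{19}}{\ell-1}\le\Big(\frac1\ell+\frac2{\ell-1}\Big)\nu\le\frac7{10}\nu.\qquad∎$$

**Proposition 5.2.** *A Hecke-stable closed set $Y$ of dimension $r\ge1$ contains a complete curve.*

*Proof.* The union of the $r$-dimensional components of $Y$ is Hecke-stable, so we may assume $Y$ is equidimensional. Let $\overline Y$ be the normalization of the closure of $Y$ in $\overline{\mathcal S}_k$. Let $\overline Y_T$ be the normalization of the closure of $p_1^{-1}Y=p_2^{-1}Y$ in $\overline{\mathcal T}_k$. We get finite maps $p_1,p_2:\overline Y_T\to\overline Y$ of degree $\nu$, étale away from the boundary.

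Let $B$ be a prime divisor of $\overline Y$ contained in the boundary. By Lemma 4.1, inertia at $B$ acts on the stalk $\Lambda$ of $\mathbf L_\ell$ unipotently and nontrivially. So it acts through its quotient $\mathbb Z_\ell(1)$. Let $N_B\ne0$ be the logarithm of the action of a generator. It is well defined up to a unit. Put
$$\Delta=\sum_Bw(N_B,\Lambda)\,B.$$

The divisors $B'$ above $B$ under $p_1$ correspond to the orbits of the decomposition group on the neighbours $\Lambda'$ of $\Lambda$. The ramification is tame, and the ramification index $e_1$ is a power of $\ell$. If $f_1$ is the residue degree, the orbit has $e_1f_1$ elements. The number $w(N_B,\Lambda')$ is constant on the orbit.

Let $B_2=p_2(B')$, and let $e_2$ be the ramification index of $p_2$ at $B'$. Computing the monodromy at $B'$ in two ways gives $e_1N_B=e_2N_{B_2}$ up to a unit. So the multiplicity of $B'$ in $p_2^*\Delta$ is
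$$e_2\,w(N_{B_2},\Lambda')=e_1\,w(N_B,\Lambda').$$
Pushing forward and applying Lemma 5.1, we get
$$p_{1*}p_2^*\Delta=\sum_B\Big(\sum_{\Lambda'}w(N_B,\Lambda')\Big)B\ \le\ \tfrac7{10}\,\nu\,\Delta.$$

On the other hand, $p_1^*\omega\cong p_2^*\omega$, so the projection formula gives
$$\omega^{r-1}\cdot p_{1*}p_2^*\Delta=\nu\,(\omega^{r-1}\cdot\Delta).$$
Since $\omega$ is ample and $\Delta$ is effective, $\Delta=0$.

Thus the boundary of $\overline Y$ has codimension at least $2$. The intersection of $r-1$ general very ample divisors is a complete curve that misses it. Its image in $Y$ is the required curve. ∎

**Lemma 5.3** (compare [Ch]). *A finite Hecke-stable set $Y$ is contained in $\mathcal S^{ss}$.*

*Proof.* Choose a finite field over which all points of $Y$ and of $p_1^{-1}Y$ are rational. Let $s\in Y$, and let $\gamma$ be the Frobenius on $\Lambda=\mathbf L_{\ell,s}$. Each neighbour of $\Lambda$ corresponds to a rational point of $\mathcal T$. So it is $\gamma$-stable, and it is identified, compatibly with Frobenius, with the stalk at a point of $Y$. By induction, $\gamma$ preserves every lattice joined to $\Lambda$ by a chain of neighbours.

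In particular $\gamma$ preserves $\mathbb Z_\ell\ell^{-j}e\oplus\Lambda_0\oplus\mathbb Z_\ell\ell^jf$ for all $j$ and all hyperbolic pairs $e,f$. Letting $j\to\infty$ gives $\gamma e\in\mathbb Z_\ell e$. So $\gamma$ fixes every isotropic line, and is therefore a scalar. Since $\gamma\in\mathrm{SO}_{21}$, it is the identity. Now apply (4). ∎

**Theorem 5.4.** *Every nonempty Hecke-stable closed set $Z\subset\mathcal S_k$ meets $\mathcal S^{ss}$.*

*Proof.* Suppose not. Let $h\le14$ be maximal with $Y=Z\cap\mathcal S_h$ nonempty. The set $Y$ is closed and Hecke-stable. By Lemma 4.2, a positive power of the ample bundle $\omega$ has a nowhere vanishing section on $Y$. So $Y$ contains no complete curve. By Proposition 5.2 it is finite, and by Lemma 5.3 it is supersingular. This is a contradiction. ∎

## 6. Proof of Theorem 1.1

### 6.1. The period correspondence

Let $\mathcal M$ be the stack over $\mathbb Z_{(p)}$ of K3 surfaces with a nef class $\xi$ of square $2d$. We do *not* require $\xi$ to be primitive, since primitivity can be lost under specialization. This is a Deligne–Mumford stack of finite type [Mau, Proposition 2.1 and its proof]. It is flat over $\mathbb Z_{(p)}$ by [De].

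Let $\mathcal M^{\rm pr}$ be the open substack where $\xi$ is primitive. Its generic fibre is geometrically connected, and is open and closed in $\mathcal M_{\mathbb Q}$.

We need the period map only in characteristic $0$. The Torelli theorem, surjectivity of the complex period map, and its descent to $\mathbb Q$ (due to Rizov; see [MP1]) give maps
$$\mathcal M^{\rm pr}_{\mathbb Q}\longleftarrow M\longrightarrow S.$$
The first is finite, étale and surjective. The second is étale and surjective. On $M$, the primitive part of $H^2(-,\mathbb Z_{\ell'}(1))$ is isomorphic to $\mathbf L_{\ell'}$ for every prime $\ell'\neq p$. All geometric points of $M$ over a geometric point $y$ of $S$ have the same underlying K3 surface, which we call $X_y$.

Let $\Gamma$ be the normalization of $\mathcal M\times\overline{\mathcal S}$ in $M$. It is normal, flat over $\mathbb Z_{(p)}$, and proper over $\mathcal M$. Its generic fibre is $M$.

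Every point of $\Gamma$ in characteristic $p$ is a specialization of a point of $M$ along a discrete valuation ring. The K3 surface has a smooth model over that ring, so its cohomology is unramified. By Lemma 4.1, $\Gamma$ maps into $\mathcal S$. By normality, the isomorphisms of local systems extend from $M$ to $\Gamma$.

Apply the flattening theorem [RG, Théorème 5.2.2] to an étale atlas of $\Gamma$. We get a blowup $\pi:\mathcal S'\to\mathcal S$, centred in the special fibre, such that the strict transform $\Gamma'$ is flat over $\mathcal S'$:
$$\mathcal M\ \xleftarrow{\ \text{proper}\ }\ \Gamma'\ \xrightarrow{\ \text{flat}\ }\ \mathcal S'\ \xrightarrow{\ \pi\ }\ \mathcal S.$$
Let $\mathcal U\subset\mathcal S'$ be the image of $\Gamma'$. It is open and contains the generic fibre. The map $\Gamma'\to\mathcal S'$ is flat of relative dimension $0$, so it has the following lifting property.

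**(L)** *Let $R$ be a Henselian discrete valuation ring. Every $R$-point of $\mathcal U$ lifts to $\Gamma'$ after a finite extension of $\operatorname{Frac}R$.*

To see this, pull back an atlas of $\Gamma'$ to $R$ and take a point over the closed point. By flatness it has a generization over the generic point, whose residue field is finite over $\operatorname{Frac}R$. The valuation of $R$ extends uniquely to that field, and this gives the lift.

Define the closed set
$$Z=\pi(\mathcal S'\setminus\mathcal U)_k\subset\mathcal S_k.$$

**Lemma 6.1.** *A point $s\in\mathcal S(k)$ lies in $Z$ if and only if it has a lift $y\in\mathcal S(\mathcal O)$ for which $X_y$ is not good. The set $Z$ is Hecke-stable.*

*Proof.* We have $\mathcal S'(\mathcal O)=\mathcal S(\mathcal O)$, and by flatness every $k$-point of $\mathcal S'$ lifts to $\mathcal O$. So for the first claim it suffices to show that $y\in\mathcal S'(\mathcal O)$ lies in $\mathcal U$ exactly when $X_y$ is good.

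If $y$ lies in $\mathcal U$, then $X_y$ is good by (L). Conversely, suppose $X_y$ is good, and choose $m\in M(\Omega)$ over $y$. By Lemma 2.1, the image of $m$ in $\mathcal M$ extends over $\mathcal O$. By properness, $m$ extends to $\Gamma'(\mathcal O)$. Its image in $\mathcal S'$ is $y$, because $\mathcal S'$ is separated. So $y$ lies in $\mathcal U$.

For $t\in\mathcal T(\Omega)$, the primitive lattices of $X_{p_1t}$ and $X_{p_2t}$ are $\ell$-neighbours in one rational Hodge structure. The full lattices $H^2(-,\mathbb Z)$ are obtained by gluing in $\xi$ at the primes dividing $2d$, where the correspondence changes nothing. So they are $\ell$-neighbours too. By Proposition 2.2, one surface is good if and only if the other is.

Since $p_1$ and $p_2$ are étale, the lifts of a point of $\mathcal T(k)$ correspond bijectively to the lifts of either of its images. Hence $p_1^{-1}Z=p_2^{-1}Z$. ∎

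### 6.2. The supersingular locus

**Proposition 6.2.** $Z\cap\mathcal S^{ss}=\emptyset$.

*Proof.* Let $P$ be a connected component of $\overline{\mathcal S}_W$, and put $C=\pi^{-1}(P\cap\mathcal S^{ss})$. Since $\mathcal S$ is normal, $\pi$ has geometrically connected fibres. So $C$ is connected by Proposition 4.3. We show that its open subset $C\cap\mathcal U$ is closed and nonempty.

First, a point of $\Gamma'_k$ lies over $\mathcal S^{ss}$ exactly when its K3 surface is supersingular. Both conditions are closed, so it suffices to compare them at points over finite fields. If $A$ is supersingular, then by (4) the Frobenius eigenvalues on $H^2(1)$ of the K3 surface are roots of unity, so its height is infinite. Conversely, if the Picard number is $22$, a power of Frobenius acts trivially, and (4) applies.

*The set $C\cap\mathcal U$ is closed.* Let $y$ be a $k[[t]]$-point of $C$ whose generic point lies in $\mathcal U$. After a finite extension, the generic point lifts to a point $\gamma$ of $\Gamma'$. The K3 surface of $\gamma$ is supersingular. By Theorem 3.1 and Lemma 2.1, after a further finite extension the image of $\gamma$ in $\mathcal M$ extends over the valuation ring. By properness, $\gamma$ extends too. Its image in $\mathcal S'$ is $y$, so the closed point of $y$ lies in $\mathcal U$.

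*The set $C\cap\mathcal U$ is nonempty.* In every characteristic there is a supersingular K3 surface $X_0/k$ of Artin invariant $1$, and its Picard lattice contains a hyperbolic plane $\langle e,f\rangle$ [RS]. The class $e+df$ is primitive of square $2d$. After a sign change and reflections it becomes a nef class $\xi_0$.

Lift $(X_0,\xi_0)$ to $\mathcal O$ by [De]. The preimage of $P_\Omega$ in $M_\Omega$ is nonempty, open and closed. So it surjects onto the connected stack $\mathcal M_\Omega^{\rm pr}$. Choose a point of this preimage over our lift. It extends to $\Gamma'(\mathcal O)$ by properness, and its reduction maps into $C\cap\mathcal U$.

Hence $C\subset\mathcal U$ for every $P$, which proves the proposition. ∎

### 6.3. Conclusion

By Lemma 6.1, Theorem 5.4 and Proposition 6.2, the set $Z$ is empty. Thus $\mathcal U=\mathcal S'$, for every $d$.

Now let $X/K$ be as in Theorem 1.1. If $X$ has potentially good reduction, inertia acts through a finite group by smooth and proper base change.

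Conversely, suppose inertia acts through a finite group for some prime different from $p$. We freely replace $K$ by finite extensions. Choose a primitive polarization $\xi$ on $X$, of degree $2d$.

The image of $\Gamma'\to\mathcal M$ is closed and contains $\mathcal M^{\rm pr}_{\mathbb Q}$. By flatness it contains $\mathcal M^{\rm pr}$. So $(X,\xi)$ lifts to a point $\gamma\in\Gamma'(K)$. By Lemma 4.1, its image in $\mathcal S$ extends over $\mathcal O_K$. Since $\pi$ is proper, its image in $\mathcal S'$ extends too. By (L), that extension lifts to a point $\gamma_1\in\Gamma'(\mathcal O_K)$. This gives a smooth proper family $\mathcal X_1$ of K3 surfaces over $\mathcal O_K$.

It remains to show that $X$ and $\mathcal X_{1,K}$ become isomorphic over $\overline K$. The pair $(\gamma,\gamma_1)$ defines a $K$-point of $\Gamma'\times_{\mathcal S'}\Gamma'$. This stack is flat over $\mathbb Z_{(p)}$ and carries two families of K3 surfaces. At points of characteristic $0$ their geometric fibres are isomorphic, by the Torelli theorem. Every other point is a specialization of such a point along a discrete valuation ring. So the geometric fibres are isomorphic there too, by Matsusaka–Mumford.

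Therefore, after a finite extension, $\mathcal X_1$ is a smooth model of $X$. ∎

## 7. Proof of Corollary 1.2

(1) A smooth model is a Kulikov model. So if $H^2$ is unramified, Theorem 1.1 verifies the standing assumption of [LM] in mixed characteristic and of [CLL] in equal characteristic. Under that assumption, those papers prove that $X$ has a smooth model over a finite unramified extension. The converse is smooth and proper base change.

(2) The Kuga–Satake variety has complex multiplication, so it has potentially good reduction everywhere, by Serre and Tate. Hence every inertia group acts on $H^2$ through a finite group, and Theorem 1.1 applies.

(3) The target of the period map is flat and separated over $\mathbb Z_{(p)}$, and the map is étale [MP1]. So it suffices to reach each $k$-point. Lift such a point to $\mathcal O$. The generic point of the lift comes from a primitively quasi-polarized K3 surface $(X,\xi)$ with unramified cohomology. By Theorem 1.1 and Lemma 2.1, there is a smooth model on which $\xi_0$ is nef.

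Suppose $\xi_0=m\xi'$ with $m\geq1$. Then $m^2\mid d$. Comparing étale cohomology at the primes different from $p$ shows that $m$ is a power of $p$. Since $p^2\nmid d$, we get $m=1$. The orientation and level data are finite étale, so they extend. We obtain an $\mathcal O$-point of the source, and by separatedness it maps to the chosen lift. ∎
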